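\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\q}{\mathfrak q}
\newcommand{\W}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Scattering for NLS with a trapping potential on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove $H^1$ scattering for the defocusing NLS on the line, with mass-critical or
mass-supercritical power, when the potential is any nonnegative measure with finite first
moment. No repulsivity is assumed. For supercritical powers and a class of sign-changing
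potentials, containing all sums of three deltas, all solutions scatter if and only if there is
no bound state. For data of finite variance we reach all short-range powers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of solutions to
\begin{equation}\label{NLS}
i\partial_tu-Hu-|u|^\alpha u=0,\qquad u(0)=\varphi\in H^1(\R),\qquad H=-\partial_x^2+V,
\end{equation}
where $\alpha>2$ and $V$ is a real Borel measure with
\begin{equation}\label{m1}
\int(1+|x|)\,d|V|<\infty .
\end{equation}
The self-adjoint operator $H$ is defined by the form $\q(u)=\int|u'|^2dx+\int|u|^2dV$ on $H^1$,
and $e^{-itH}$ is a uniformly bounded group on $H^1$. Since the nonlinearity is locally Lipschitz
on $H^1$, the usual Cauchy theory applies. There is a unique solution $u\in C(\R;H^1)$, depending
continuously on $\varphi$, and $u\in C(\R;D(H))\cap C^1(\R;L^2)$ if $\varphi\in D(H)$. The mass and
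the energy
$$E=\q(u)+\frac2{\alpha+2}\int|u|^{\alpha+2}dx$$
are conserved, and they bound $\sup_t\|u(t)\|_{H^1}$. We say that $u$ \emph{scatters} if there are
$\varphi_\pm\in H^1$ with
$$\|u(t)-e^{-itH}\varphi_\pm\|_{H^1}\longrightarrow0\qquad\text{as }t\to\pm\infty .$$

For $V=0$, scattering is due to Nakanishi \cite{Na} when $\alpha>4$ and to Dodson \cite{Do} when
$\alpha=4$. Banica and Visciglia \cite{BV} proved it for $V=q\delta_0$, $q>0$ and $\alpha>4$ (their
normalization differs from ours by a dilation). Lafontaine \cite{La1} treated $\alpha>4$ and
$V\geq0$ with $V,xV\in W^{1,1}$ and $xV'\leq0$. See Forcella--Visciglia \cite{FV} for steplike
potentials and D'Ancona--Zanni \cite{DZ} for variable coefficients. All these works on potentials
end with a virial argument that needs repulsivity, and \cite{FV} asks whether that hypothesis is
necessary. For general localized potentials and $\alpha>4$, Soffer and Stewart \cite{SS} split the
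solution into a free wave and a weakly localized part, which they do not exclude. In higher
dimension, scattering is known for the unstable trapping between two repulsive potentials
\cite{La2}, for strong trapping compensated by damping \cite{LS}, and at the mass-critical power
for the inverse-square potential \cite{IS}. To our knowledge, large data scattering on the line
was open for $V=q\delta_{-1}+q\delta_1$ with $q$ large, and for $V=q\delta_0$ with $\alpha=4$.

Our first result removes repulsivity and includes the mass-critical power.

\begin{thm}\label{main}
Let $V\geq0$ satisfy \eqref{m1} and let $\alpha\geq4$. Then every solution of \eqref{NLS}
scatters, and
\begin{equation}\label{bound}
\|u\|_{L^4(\R;L^\infty)}\leq C(V,\alpha,\|\varphi\|_{H^1}).
\end{equation}
\end{thm}

The potential may also have a well. We write $V\in\W$ if \eqref{m1} holds and there are real
numbers $a\leq x_0\leq b$ such that
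$$V\geq0\ \text{ on }\R\setminus[a,b],\qquad V\leq0\ \text{ on }(a,x_0)\cup(x_0,b).$$
The masses at $a$, $x_0$, $b$ are arbitrary. Thus $\W$ contains all $V\geq0$ satisfying \eqref{m1},
all sums of three deltas of any signs, and all $q\delta_0+W$ with $W\leq0$ compactly supported.
We call $H$ \emph{resonant} if $-\phi''+V\phi=0$ has a nonzero bounded solution. At times we assume
\begin{equation}\label{m2}
\int x^2\,d|V|<\infty .
\end{equation}

\begin{thm}\label{sharp}
Let $V\in\W$.
\begin{enumerate}
\item[(i)] If $H\geq0$ is not resonant and $\alpha\geq4$, all solutions scatter and satisfy
\eqref{bound}.
\item[(ii)] If $H\geq0$, \eqref{m2} holds and $\alpha>4$, the same is true whether or not $H$ is
resonant.
\item[(iii)] If $H$ is not nonnegative, some solution does not scatter.
\end{enumerate}
In particular, for $\alpha>4$ and under \eqref{m2}, all solutions scatter if and only if $H\geq0$.
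\end{thm}

For $\alpha<4$, scattering of all $H^1$ solutions appears to be open even when $V=0$. For $V=0$ and
data of finite variance, it holds for $\alpha>2$ by Tsutsumi--Yajima \cite{TY} and
Burq--Georgiev--Tzvetkov--Visciglia \cite{BGTV}, and fails for $\alpha\leq2$ by Barab \cite{Ba}.
We obtain the same range with trapping.

\begin{thm}\label{sigma}
Let $V\in\W$ satisfy \eqref{m2}, with $H\geq0$ not resonant (for instance $V\geq0$, $V\neq0$).
If $2<\alpha<4$, $\varphi\in H^1$ and $x\varphi\in L^2$, then $u$ scatters.
\end{thm}

The main point is a Morawetz multiplier built from a positive solution of $-\phi''+V\phi=0$.
Formally,
$$\frac d{dt}\int\phi^{-2}\Im(\bar uu')\,dx=\int(\phi^{-2})'
\Big(2\Big|u'-\frac{\phi'}\phi u\Big|^2+\frac\alpha{\alpha+2}|u|^{\alpha+2}\Big)dx .$$
The derivative of $V$ has disappeared, and the sign is governed by the monotonicity of $\phi$. If
$V\geq0$, then $\phi$ is convex and can be chosen monotone, however many barriers $V$ has. A variant
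of this identity gives integrable decay of the local energy. We then compare the solution on each
half-line with an odd solution of the equation with $V=0$. No profile decomposition is needed.

We expect the criterion $H\geq0$ to hold for every $V$ satisfying \eqref{m1} and every
$\alpha\geq4$. We do not prove this outside $\W$, nor in the resonant case when $\alpha=4$ or
\eqref{m2} fails. We also do not treat $L^2$ data, or describe the dynamics when bound states are
present.

\begin{notation}
We write $f(u)=|u|^\alpha u$, $j=\Im(\bar uu')$, $\|\cdot\|_p$ for the $L^p_x$ norm,
$(\cdot,\cdot)$ for the $L^2$ product, and $L^pL^r=L^p_tL^r_x$. Unless stated otherwise, constants
may depend on $V$, $\alpha$ and an upper bound for $\|\varphi\|_{H^1}$. After a translation we
assume $x_0=0$. For bounded Lipschitz $\omega$, the equation gives
\begin{equation}\label{mass}
\frac d{dt}\int\omega|u|^2=2\int\omega'j .
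\end{equation}
\end{notation}

\section{Morawetz estimates}

Throughout this section $V\in\W$ and $H\geq0$.

\subsection{Factorization of $H$}
The representation \eqref{ric} below is familiar in inverse scattering, see
Hryniv--Mykytyuk--Perry \cite{HMP}. What matters here is \eqref{sign}.

\begin{lem}\label{fact}
There are $c\geq0$ and a Lipschitz function $\phi>0$, with $\phi(0)=1$ and with positive limits
$\ell_\pm$ at $\pm\infty$, such that $h=\phi'/\phi$ and $D=\partial_x-h$ satisfy
\begin{gather}
V=h'+h^2+c\delta_0,\qquad \q(u)=\|Du\|_2^2+c|u(0)|^2,\label{ric}\\
|h(x)|\leq C|V|(\{y:|y|\geq|x|\}).\label{hdec}
\end{gather}
Moreover, with $\psi_0(x)=\phi(x)^{-2}\int_0^x\phi^2$, we have almost everywhere
\begin{equation}\label{sign}
xh(x)\leq0\ \text{ outside }[a,b],\qquad 2h\psi_0\leq\tfrac23\ \text{ on }[a,b].
\end{equation}
If $c=0$, then $H$ is resonant. If $V\geq0$ and $V\neq0$, then $H$ is not resonant.
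\end{lem}

\begin{proof}
By \eqref{m1}, Volterra iteration solves
$$\phi_+(x)=1+\int_{(x,\infty)}(y-x)\phi_+(y)\,dV(y).$$
Then $\phi_+''=V\phi_+$, $\phi_+(+\infty)=1$ and $\phi_+'(x)=-\int_{(x,\infty)}\phi_+dV$ a.e.
Let $\eta_R=\eta(\cdot/R)$, where $\eta\in C_c^\infty$ is real and equals $1$ near $0$.

Suppose that $\phi_+$ vanishes, and let $x_1$ be its largest zero. By uniqueness for the ODE,
$\phi_+'(x_1+)\neq0$. For $g_R=\eta_R\phi_+1_{x>x_1}$, integration by parts gives
$\q(g_R)\leq\int_{x_1}^\infty(\eta_R')^2\phi_+^2\to0$. On the other hand,
$\q(g_R,g)=-\phi_+'(x_1+)g(x_1)$ for any real test function $g$ and large $R$. This contradicts the
Cauchy--Schwarz inequality for $\q\geq0$. So $\phi_+>0$, and likewise the solution $\phi_-$
normalized at $-\infty$ is positive.

Set $\phi=\phi_\pm/\phi_\pm(0)$ for $\pm x\geq0$. Then $-\phi''+V\phi=c\delta_0$ for some real $c$,
which gives \eqref{ric}. Since $\q(\eta_R\phi)\to c$, we have $c\geq0$. The formula for $\phi_+'$
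and its analogue for $\phi_-'$ give \eqref{hdec} and the first part of \eqref{sign}. On $(0,b)$ the
function $\phi$ is concave. Hence, at a point of this interval where $\phi'(x)>0$,
$$2h\psi_0=\frac{2\phi'(x)}{\phi(x)^3}\int_0^x\phi^2
\leq\frac2{\phi(x)^3}\int_0^x\phi^2\phi'\leq\frac23 .$$
The interval $(a,0)$ is symmetric.

If $c=0$, then $\phi$ is a bounded solution. Finally, a bounded solution is a multiple of $\phi_+$,
because the solution $\phi_+\int_0^x\phi_+^{-2}$ is unbounded. If $V\geq0$, then $\phi_+$ is convex,
so it is bounded only when it is constant, that is, when $V=0$.
\end{proof}

By \eqref{hdec}, $h\in L^1\cap L^\infty$ and $xh$ is bounded. Under \eqref{m2} we also have
$xh\in L^1$ and $x^2h\to0$ at infinity.

\subsection{The general identity}

\begin{lem}\label{ident}
Let $\theta\in L^1$ be real, bounded and Lipschitz. Set $\psi=\phi^{-2}\int_0^x\theta\phi^2$, so that
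$\psi'=\theta-2h\psi$. If $\varphi\in D(H)$, then
\begin{equation}\label{mor}
\frac d{dt}\int\psi j=\int\psi'\Big(2|Du|^2+\frac\alpha{\alpha+2}|u|^{\alpha+2}\Big)
+\int\theta'\Re(\bar uDu)+c\,\theta(0)|u(t,0)|^2 .
\end{equation}
For $\varphi\in H^1$ the identity holds after integration in time.
\end{lem}

\begin{proof}
The function $\psi$ is bounded and Lipschitz. Put $v=Du$. Since $u\in C^1L^2\cap CH^1$,
$$\frac d{dt}\int\psi j=\Im\int\bar u_t(2\psi u'+\psi'u)
=\Re\int\overline{(Hu+f(u))}\,(2\psi u'+\psi'u).$$
The term $f(u)$ contributes $\frac\alpha{\alpha+2}\int\psi'|u|^{\alpha+2}$. For the other term we
write $2\psi u'+\psi'u=2\psi v+\theta u$. On each open half-line $Hu=-v'-hv$, so $v$ is $H^1$ there.
As $\psi(0)=0$,
$$\Re\int\overline{Hu}\;2\psi v=\int(\psi'-2h\psi)|v|^2 .$$
Since $\theta u\in H^1$ and $D(\theta u)=\theta v+\theta'u$, \eqref{ric} gives
$$\Re\int\overline{Hu}\;\theta u=\int\theta|v|^2+\int\theta'\Re(\bar uv)+c\,\theta(0)|u(t,0)|^2 .$$
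We add these and use $\psi'-2h\psi+\theta=2\psi'$. The last assertion follows by density.
\end{proof}

\subsection{The case $c>0$}
The computation with an exponential weight in the next proof adapts the one of Cuccagna--Maeda
\cite{CM} for a single delta, which in turn follows Kowalczyk, Martel and Mu\~noz.

\begin{prop}\label{local}
If $c>0$, then $\int_\R\|u(t)\|_{H^1(-R,R)}^2\,dt\leq C_R$ for every $R>0$.
\end{prop}

\begin{proof}
For $\kappa>0$, take $\theta=1$ on $[a,b]$ and
$$\theta=\exp\Big(-\kappa\int_b^x\phi^{-2}\Big)\ \text{ for }x>b,\qquad
\theta=\exp\Big(-\kappa\int_x^a\phi^{-2}\Big)\ \text{ for }x<a.$$
By \eqref{sign}, $\psi'\geq\frac13$ on $[a,b]$ and $\psi'\geq\theta$ elsewhere. Let
$z=\theta^{1/2}u/\phi$. For $x>b$ we have $\theta'=-\kappa\phi^{-2}\theta$ and
$\theta^{1/2}Du=\phi z'+\frac\kappa2\phi^{-1}z$. Therefore
$$2\theta|Du|^2+\theta'\Re(\bar uDu)=2\phi^2|z'|^2+\frac\kappa2(|z|^2)' .$$
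For $x<a$ the same holds with $-\kappa$ in place of $\kappa$. On $[a,b]$ we have $Du=\phi z'$. Hence
the right side of \eqref{mor} is at least
$$\frac23\int\phi^2|z'|^2+c|z(0)|^2-\frac\kappa2\big(|z(a)|^2+|z(b)|^2\big).$$
We have $|z(x)|^2\leq2|z(0)|^2+2|x|\|z'\|_2^2$. So, for $\kappa$ small depending only on $V$, the
last expression controls $\|z'\|_2^2+|z(0)|^2$, and hence $\|u\|_{H^1(-R,R)}^2$. It remains to
integrate in time and use $|\int\psi j|\leq\|\psi\|_\infty\|u\|_2\|u'\|_2$.
\end{proof}

\subsection{The case $c=0$}
Here we use an interaction functional, as in Planchon--Vega \cite{PV} and
Colliander--Grillakis--Tzirakis \cite{CGT}. To keep the sign given by \eqref{sign}, we let each point
interact with its mirror image as well.

\begin{prop}\label{inter}
If $c=0$ and \eqref{m2} holds, then $\|u\|_{L^{\alpha+8}(\R;L^\infty)}\leq C$.
\end{prop}

\begin{proof}
We may assume $\varphi\in D(H)$. Let $\beta=\phi^2/\ell_\pm^2$ for $\pm x>0$, and let
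$\sigma(x)=\int_0^x\beta$. Then $\sigma$ is bi-Lipschitz and $|\log\beta(x)|\leq C/(1+|x|)$, because
$(1+|x|)h\in L^1$. For a large $A$ put
$$G(s)=(1+|s|/A)^{-2},\qquad G_\pm=G(\sigma(x)\pm\sigma(y)),\qquad \Theta(x,y)=G_++G_-,$$
$$\Psi(x,y)=\phi(x)^{-2}\int_0^x\Theta(\cdot,y)\phi^2
=\frac1{\beta(x)}\int_{\sigma(y)-\sigma(x)}^{\sigma(y)+\sigma(x)}G(s)\,ds .$$
Both $G_+$ and $G_-$ are symmetric in $(x,y)$, and $\Psi$ is bounded. Since $|G'|\leq2G/A$, the
function $\Theta(\cdot,y)$ is constant on $[a,b]$ up to a factor $1+O(1/A)$. So \eqref{sign} gives,
for $A$ large,
\begin{equation}\label{Psix}
\Psi_x\geq\Theta/4\ \text{ everywhere},\qquad\Psi_x\geq\Theta\ \text{ if }x\notin[a,b].
\end{equation}

Let $I(t)=\iint\Psi(x,y)j(x)|u(y)|^2dxdy$, which is bounded in $t$. We apply Lemma \ref{ident} with
$\theta=\int\Theta|u(y)|^2dy$ and $\psi=\int\Psi|u(y)|^2dy$, and add the term $\int\psi_tj$. Write
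$\zeta=\bar uDu$, so that $j=\Im\zeta$. By \eqref{mass},
$$\psi_t(x)=2\int\frac{\beta(y)}{\beta(x)}(G_+-G_-)\Im\zeta(y)\,dy .$$
Next, $\Theta_x=\frac{\beta(x)}{\beta(y)}\partial_y(G_+-G_-)$. Also $G_+=G_-$ at $y=0$, and
$(|u|^2/\beta)'=2\Re\zeta/\beta$ on each half-line. Integrating by parts on each half-line, we get
$$\theta_x(x)=-2\int\frac{\beta(x)}{\beta(y)}(G_+-G_-)\Re\zeta(y)\,dy .$$
Set $\lambda=\log\beta(x)-\log\beta(y)$. Symmetrizing in $(x,y)$, we obtain
\begin{multline*}
I'=\frac\alpha{\alpha+2}\iint\Psi_x|u(x)|^{\alpha+2}|u(y)|^2
+\iint\Big[\Psi_x(x,y)|Du(x)|^2|u(y)|^2\\
+\Psi_x(y,x)|Du(y)|^2|u(x)|^2-2\cosh\lambda\,(G_+-G_-)\Re\big(\zeta(x)\zeta(y)\big)\Big],
\end{multline*}
where $\Psi_x$ always means the derivative in the first variable. The bracket is nonnegative if
\begin{equation}\label{disc}
\cosh\lambda\;|G_+-G_-|\leq\big(\Psi_x(x,y)\Psi_x(y,x)\big)^{1/2}.
\end{equation}
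Let $m=\min(|\sigma(x)|,|\sigma(y)|)$ and $\varrho=(1+2m/A)^{-2}$. The ratio of the smaller of
$G_\pm$ to the larger is at least $\varrho$, so $|G_+-G_-|\leq(1-\varrho)\Theta$. Moreover
$\cosh\lambda\leq1+C_1/(1+m)^2$, with $C_1$ independent of $A$. If $m\leq\sqrt A$, then
$1-\varrho\leq4/\sqrt A$, and \eqref{disc} follows from the first bound in \eqref{Psix}. If
$m>\sqrt A$, then $x,y\notin[a,b]$ and $m^2\varrho\geq A/9\geq C_1$. Thus
$(1-\varrho)\cosh\lambda\leq1$, and \eqref{disc} follows from the second bound. We conclude that
$$\int_\R\iint_{|x-y|\leq1}|u(t,x)|^{\alpha+2}|u(t,y)|^2\,dx\,dy\,dt\leq C .$$
Let $B\geq\sup_t\|u(t)\|_{H^1}$. By H\"older continuity, $|u(t)|\geq\frac12\|u(t)\|_\infty$ on an
interval of length $\|u(t)\|_\infty^2/(4B^2)\leq1$. So the inner double integral is at least
$C^{-1}\|u(t)\|_\infty^{\alpha+8}$.
\end{proof}

\section{Preliminary results}

\subsection{Strichartz estimates}
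In the resonant case we need the following estimate, proved in the Appendix.

\begin{prop}\label{disp}
If $H=D^*D$, where $D=\partial_x-h$ and $h\in L^1\cap L^\infty$ is real, then
$\|e^{-itH}\|_{L^1\to L^\infty}\leq C|t|^{-1/2}$.
\end{prop}

By \cite{KT}, solutions of $iw_t-Hw=F$ on an interval containing $t_0$ then satisfy
\begin{equation}\label{str}
\|w\|_{L^6L^6}+\|w\|_{L^4L^\infty}\leq C\big(\|w(t_0)\|_2+\|F\|_{L^{6/5}L^{6/5}}\big).
\end{equation}

When $c>0$ we use only the Dirichlet Laplacian on $\R_+=(0,\infty)$. Let $\mu\neq0$ be a finite
positive measure on $\R_+$ with $[\mu]:=\int x\,d\mu<\infty$. For functions on $I\times\R_+$, put
$$\|w\|_{Y(I)}=\|w\|_{L^\infty L^2}+\|w\|_{L^4L^\infty}+[\mu]^{-1/2}\|w\|_{L^2L^2(\mu)} .$$
The next lemma combines Kato smoothing with the Christ--Kiselev lemma, as in Rodnianski--Schlag
\cite{RS}.

\begin{lem}\label{half}
Let $I=[t_0,t_1]$, and let $w\in C(I;H^1_0(\R_+))$ solve $iw_t+w''=F+g\mu$. Then, with an absolute
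constant $C_0$,
$$\|w\|_{Y(I)}\leq C_0\big(\|w(t_0)\|_2+\|F\|_{L^1L^2}+[\mu]^{1/2}\|g\|_{L^2L^2(\mu)}\big).$$
\end{lem}

\begin{proof}
After mollifying in time, we may assume that each term in Duhamel's formula is continuous with
values in $H^1_0$. The Dirichlet group $S(t)$ is the free group acting on odd functions, so it maps
$L^2$ into $L^4L^\infty$. If $\tilde w_0$ is the unitary sine transform of $w_0$, Plancherel's
theorem in $t$ gives
$$\int_\R|S(t)w_0(x)|^2dt=2\int_0^\infty\frac{\sin^2(kx)}k|\tilde w_0(k)|^2dk\leq2x\|w_0\|_2^2 .$$
So $\|S(t)w_0\|_Y\leq C\|w_0\|_2$, and Minkowski's inequality handles $F$.

By duality, $\|\int S(-s)(g(s)\mu)\,ds\|_2\leq(2[\mu])^{1/2}\|g\|_{L^2L^2(\mu)}$. This bounds the
Duhamel term $w_g$ of $g\mu$ in $L^\infty L^2$. It also bounds $\int S(t-s)(g(s)\mu)\,ds$ in
$L^4L^\infty$. The Christ--Kiselev lemma \cite{CK} says that a bound from $L^p_t$ to $L^r_t$ with
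$p<r$ survives the restriction to $s<t$. Since $2<4$, we get the $L^4L^\infty$ bound for $w_g$.

Finally, extend $g$ by zero and take the Fourier--Laplace transform in time, at a point $\tau=k^2$
with $\Im\tau>0$, $\Im k>0$. We find $\hat w_g(x)=-\int K(x,y)\hat g(y)\,d\mu(y)$, where
$$K(x,y)=\frac12\int_{|x-y|}^{x+y}e^{iks}ds,\qquad|K(x,y)|\leq\min(x,y)\leq\sqrt{xy}.$$
This operator has norm at most $[\mu]$ on $L^2(\mu)$. Plancherel's theorem and the limit
$\Im\tau\to0$ give $\|w_g\|_{L^2L^2(\mu)}\leq[\mu]\|g\|_{L^2L^2(\mu)}$.
\end{proof}

\subsection{Nonlinear consequences}

\begin{lem}\label{crit}
If $\alpha\geq4$ and $u\in L^4(\R;L^\infty)$, then $u$ scatters.
\end{lem}

\begin{proof}
We have $\|f(u)\|_{H^1}\leq C\|u\|_\infty^\alpha\|u\|_{H^1}\leq C\|u\|_\infty^4$, which is integrable
in time. By Duhamel's formula, $e^{itH}u(t)$ converges in $H^1$ as $t\to\pm\infty$.
\end{proof}

\begin{prop}\label{res}
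Let $V\in\W$ satisfy \eqref{m2}, with $H\geq0$ and $c=0$. If $\alpha>4$, then \eqref{bound} holds.
\end{prop}

\begin{proof}
Proposition \ref{inter} and conservation of mass bound $u$ in $L^{\alpha+10}(\R\times\R)$. Split
$\R$ into a controlled number of intervals on which this norm is at most $\delta$. Let
$\ep=\min(\alpha-4,1)$, so that $|f(u)|\leq C|u|^{5+\ep}$. The exponent $\frac65(5+\ep)$ lies strictly
between $6$ and $\alpha+10$. Let $X$ be the left side of \eqref{str} for $u$, on a compact
subinterval of one of our intervals. By interpolation, for some $\vartheta\in(0,1)$,
$$X\leq C\|\varphi\|_2+C\big(\delta^\vartheta X^{1-\vartheta}\big)^{5+\ep}.$$
For $\delta$ small, a continuity argument bounds $X$. We then sum over the intervals.
\end{proof}

\begin{cor}\label{free}
If $V=0$ and $\alpha\geq4$, then \eqref{bound} holds.
\end{cor}

\begin{proof}
For $\alpha>4$ this is known \cite{Na,PV}, and it is also the case $h=0$ of Proposition \ref{res}.
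For $\alpha=4$ it follows from Dodson's theorem \cite{Do}: solutions of $iu_t+u''=|u|^4u$ with
$\|u(0)\|_2\leq m$ are global, and their admissible Strichartz norms, including $L^4L^\infty$, are
bounded by a constant depending only on $m$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sharp}}

\subsection{Comparison with the equation without potential}
We treat the commutator with a cutoff as a source term controlled by local decay. For linear
equations this device goes back to Staffilani--Tataru \cite{ST}.

\begin{prop}\label{comp}
Let $V\in\W$, with $H\geq0$ and $c>0$. If $\alpha\geq4$, then \eqref{bound} holds.
\end{prop}

\begin{proof}
Fix a smooth $\chi_0:\R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let
$\eta>0$ be small, to be chosen, and take $R\geq1$ with $\int_{(R,\infty)}x\,d|V|\leq\eta$. Put
$$\chi=\chi_0(\cdot-R),\qquad U=\chi u,\qquad
\mu=1_{(R,\infty)}|V|+\frac\eta{R+1}1_{(R,R+1)}dx .$$
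Then $[\mu]\leq2\eta$, and
$$iU_t+U''=f(U)+VU+\mathcal E,\qquad \mathcal E=2\chi'u'+\chi''u+(\chi-\chi^{\alpha+1})f(u).$$
We have $VU=eU\mu$ with $|e|\leq1$. The error $\mathcal E$ is supported in $[R,R+1]$, so
$\mathcal E=g\mu$ with
$$\|g(t)\|_{L^2(\mu)}^2\leq\frac{R+1}\eta\|\mathcal E(t)\|_2^2
\leq C\,\frac{R+1}\eta\|u(t)\|_{H^1(R,R+1)}^2 .$$
By Proposition \ref{local}, we can split $\R$ into at most $N(R,\eta)$ intervals on each of which
$[\mu]^{1/2}\|g\|_{L^2L^2(\mu)}\leq\eta$. Let $I=[t_0,t_1]$ be contained in one of them.

Let $Z$ solve \eqref{NLS} with $V=0$, with $Z(t_0)$ the odd extension of $U(t_0)|_{\R_+}$. Then $Z$
is odd for all times. The norms of $U$ and $Z$ in $L^\infty H^1$, and by Corollary \ref{free} the
norm of $Z$ in $L^4L^\infty$, are bounded independently of $R$, $\eta$ and $I$. Lemma \ref{half} with
$F=f(Z)$ gives $\|Z\|_{Y(I)}\leq K$, with $K$ also independent of $R$, $\eta$ and $I$.

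On $\R_+$ let $w=U-Z$. Then $w(t_0)=0$ and
$$iw_t+w''=f(Z+w)-f(Z)+\big(e(Z+w)+g\big)\mu .$$
As $Z$ and $w$ are uniformly bounded, $|f(Z+w)-f(Z)|\leq C(|Z|^4+|w|^4)|w|$. For
$I'=[t',t'']\subset I$ and $X=\|w\|_{Y(I')}$, Lemma \ref{half} yields
$$X\leq C_0\|w(t')\|_2+C_2\big(\|Z\|_{L^4(I';L^\infty)}^4+X^4\big)X+2C_0\eta(X+K)+C_0\eta,$$
with $C_2$ independent of $R$ and $\eta$. Split $I$ into at most $N_1=N_1(C_2,K)$ intervals $I'$ with
$C_2\|Z\|^4_{L^4(I';L^\infty)}\leq\frac14$. If $2C_0\eta\leq\frac14$ and $C_2X^4\leq\frac14$, we obtain
$$X\leq4C_0\big(\|w(t')\|_2+(2K+1)\eta\big).$$
The quantity $X$ is continuous in $t''$. So, if $\eta$ is small in terms of $C_0,C_2,K,N_1$, a
continuity argument and induction over the $N_1$ intervals give $\|w\|_{Y(I)}\leq1$. We fix such an
$\eta$, and then $R$. Thus $\|U\|_{L^4(I;L^\infty)}\leq K+1$. Summing over the $N(R,\eta)$ intervals,
we bound $u$ in $L^4(\R;L^\infty(R+1,\infty))$.

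The same argument bounds $u$ in $L^4(\R;L^\infty(-\infty,-R'))$ for some $R'$. On the remaining
bounded interval $J$ we have $\|u\|_{L^\infty(J)}^4\leq C\|u\|_{H^1(J)}^2$, and Proposition
\ref{local} applies again.
\end{proof}

If $H\geq0$ is not resonant, then $c>0$ by Lemma \ref{fact}. So Proposition \ref{comp} and Lemma
\ref{crit} prove Theorem \ref{sharp}(i). Adding Proposition \ref{res} for $c=0$ proves (ii). Theorem
\ref{main} follows from (i) and Lemma \ref{fact} if $V\neq0$, and from Corollary \ref{free} and Lemma
\ref{crit} if $V=0$.

\subsection{Necessity of the condition $H\geq0$}
We prove Theorem \ref{sharp}(iii) by the usual variational construction. Take
$0<\omega<-\inf\operatorname{spec}H$ and consider on $H^1$ the functional
$$\mathcal S(v)=\q(v)+\omega\|v\|_2^2+\frac2{\alpha+2}\|v\|_{\alpha+2}^{\alpha+2}.$$
It takes negative values. It is coercive, because
$$\|v\|_\infty^{2+\alpha/2}\leq C\int|v|^{1+\alpha/2}|v'|
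\leq C\big(\|v'\|_2^2+\|v\|_{\alpha+2}^{\alpha+2}\big).$$
It is weakly lower semicontinuous, since $\int|v|^2dV$ is weakly sequentially continuous by dominated
convergence. A minimizer $Q\neq0$ solves $(H+\omega)Q+f(Q)=0$, so $e^{i\omega t}Q$ solves
\eqref{NLS}. If this solution scattered, $e^{it(H+\omega)}Q$ would converge in $L^2$. Then, for
every $s$,
$$\|e^{is(H+\omega)}Q-Q\|_2=\lim_{t\to\infty}\|e^{i(t+s)(H+\omega)}Q-e^{it(H+\omega)}Q\|_2=0 .$$
Hence $(H+\omega)Q=0$ and $f(Q)=0$, a contradiction. \qed

\section{Proof of Theorem \ref{sigma}}

Here $c>0$. By time reversal it suffices to consider $t\to+\infty$. Truncating weights in
\eqref{mass}, we see that $\|xu(t)\|_2\leq C(1+t)$ and that \eqref{mass} extends to weights with
$|\omega'|\leq C(1+|x|)$. In this section constants also depend on $\|x\varphi\|_2$.

\subsection{A pseudoconformal estimate}

\begin{lem}\label{pc}
As $t\to\infty$,
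$$\Big\|u'-\frac{ix}{2t}u\Big\|_2^2+\|u\|_{\alpha+2}^{\alpha+2}+\sup_x\frac{|u(t,x)|^2}{1+|x|}
=o(t^{-1}).$$
\end{lem}

\begin{proof}
Take $\theta=e^{-\ep|x|}$ in the integrated form of \eqref{mor} and let $\ep\to0$. Since $xh$ is
bounded, dominated convergence gives \eqref{mor} for $\theta=1$ and $\psi=\psi_0$. Let
$F=\frac2{\alpha+2}|u|^{\alpha+2}$ and
$$\Gamma(t)=\Big\|tDu-\frac i2\psi_0u\Big\|_2^2+ct^2|u(t,0)|^2+t^2\!\int F
=t^2E-t\int\psi_0j+\frac14\int\psi_0^2|u|^2 .$$
Set $\gamma=2-\alpha/2\in(0,1)$. From \eqref{mass}, \eqref{mor} and $\psi_0'=1-2h\psi_0$,
$$\Gamma'=\gamma t\int F+ct|u(t,0)|^2
+\int2h\psi_0\Big(2t|Du|^2+\frac\alpha2tF-\psi_0j\Big).$$
For $t\geq1$, the second term and the part of the last integral over $[a,b]$ are at most $t\ell(t)$,
where $\ell\in L^1$ by Proposition \ref{local}. Outside $[a,b]$ we have $h\psi_0\leq0$ and
$2t|Du|^2-\psi_0j\geq-\psi_0^2|u|^2/(8t)$. So that region contributes at most
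$\frac1{4t}\int|h||\psi_0|^3|u|^2$. This is $o(1)$, because $|h||\psi_0|^3=o(|x|)$ and
$\int|x||u|^2\leq Ct$. Thus
$$(t^{-\gamma}\Gamma)'\leq t^{1-\gamma}\ell(t)+o(t^{-\gamma}),$$
and integration gives $\Gamma=o(t)$.

This bounds $\|u\|_{\alpha+2}$ and $u(t,0)$ as claimed. The pointwise bound follows from
$|(|u|/\phi)'|\leq\phi^{-1}|Du-\frac{i\psi_0}{2t}u|$, and it implies $\|hu\|_2^2=o(t^{-1})$. Finally,
$\psi_0-x=-\int_0^x2h\psi_0$ is bounded, which gives the estimate for $u'-\frac{ix}{2t}u$.
\end{proof}

\subsection{Convergence of the profile}
We follow the duality argument of \cite{TY}, and then upgrade to $H^1$ in the spirit of \cite{BGTV}.
Let $M_tg(x)=t^{-1/2}e^{ix^2/4t}g(x/t)$, which is unitary on $L^2$. It satisfies
\begin{equation}\label{Mt}
(i\partial_t+\partial_x^2)M_tg=t^{-2}M_tg'',\qquad
\partial_xM_tg=M_t\big(\tfrac i2\xi g+t^{-1}g'\big),
\end{equation}
where $\xi$ is the variable of $g$. Write $u(t)=M_t\Phi(t)$ and $\nu=\frac{\alpha-2}{2(\alpha+2)}>0$.
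By Lemma \ref{pc},
\begin{equation}\label{Phi}
\|\Phi'(t)\|_2=o(t^{1/2}),\qquad\|\Phi(t)\|_{\alpha+2}=o(t^\nu),\qquad\Phi(t,0)=o(1).
\end{equation}

\smallskip\noindent\emph{First step: $\Phi(t)$ converges in $L^2$.}
For $g\in C_c^\infty(\R\setminus\{0\})$,
$$i\frac d{dt}(\Phi,g)=t^{-2}(\Phi',g')+\int u\,\overline{M_tg}\,dV+(f(u),M_tg).$$
We have $|M_tg(x)|\leq t^{-1}|x|^{1/2}\|g'\|_2$ and
$\|M_tg\|_{\alpha+2}=t^{-\frac\alpha{2(\alpha+2)}}\|g\|_{\alpha+2}$. By Lemma \ref{pc}, the right side
is at most $C(t^{-3/2}\|g'\|_2+t^{-1-\nu}\|g\|_{\alpha+2})$ in modulus. So for $t\geq s\geq1$,
$$|(\Phi(t)-\Phi(s),g)|\leq C\big(s^{-1/2}\|g'\|_2+s^{-\nu}\|g\|_{\alpha+2}\big).$$
By density this holds for all $g\in H^1$ with $g(0)=0$. Choose
$g(\xi)=\Phi(s,\xi)-\Phi(s,0)\eta(s\xi)$, where $\eta\in C_c^\infty$ and $\eta(0)=1$. By \eqref{Phi},
the right side and $\|g-\Phi(s)\|_2$ tend to zero as $s\to\infty$. By conservation of mass,
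$$\|\Phi(t)-\Phi(s)\|_2^2=-2\Re(\Phi(t)-\Phi(s),\Phi(s))\longrightarrow0$$
as $s\to\infty$, uniformly in $t\geq s$.

\smallskip\noindent\emph{Second step: $\xi\Phi(t)$ converges in $L^2$.}
Let $\omega=(|x|-Lt)_+$ with $L>0$. By \eqref{mass},
$$\frac d{dt}\int\omega^2|u|^2=\frac2t\int\omega^2|u|^2
+4\int\omega\operatorname{sgn}(x)\Im\Big(\bar u\Big(u'-\frac{ix}{2t}u\Big)\Big).$$
Since $\|\omega u\|_2/t=\|(|\xi|-L)_+\Phi(t)\|_2$, Lemma \ref{pc} gives
$$\|(|\xi|-L)_+\Phi(t)\|_2\leq\|(|\xi|-L)_+\Phi(s)\|_2+Cs^{-1/2},\qquad t\geq s\geq1,$$
uniformly in $L$. Taking first $s$ and then $L$ large, we see that the tails of $\xi\Phi(t)$ are
uniformly small in $L^2$ for large $t$. Together with the first step, this proves the claim.

\smallskip\noindent\emph{Third step: conclusion.}
By the first two steps, \eqref{Mt} and \eqref{Phi}, for each $\ep>0$ there is
$g\in C_c^\infty(\R\setminus\{0\})$ with $\limsup_{t\to\infty}\|u(t)-M_tg\|_{H^1}\leq\ep$. It therefore
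suffices to show that $e^{itH}M_tg$ converges in $H^1$. For some $\delta>0$,
$$\|VM_tg\|_{H^{-1}}\leq Ct^{-1/2}|V|(\{|x|\geq\delta t\}).$$
This tends to zero, and it is integrable at $t=\infty$ by \eqref{m1}. By \eqref{Mt},
$e^{itH}M_tg$ converges in $H^{-1}$. Moreover,
$$M_tg=(1+H)^{-1}(1-\partial_x^2)M_tg+(1+H)^{-1}VM_tg$$
is the sum of a function bounded in $D(H)$ and a function tending to zero in $H^1$. Interpolation
between $H^{-1}$ and $D(H)$, in the scale of powers of $1+H$, gives convergence in $H^1$. \qed

\section{Appendix}

We prove Proposition \ref{disp} by the Wiener algebra method of Goldberg--Schlag \cite{GS}, applied
to a first order system. Let $\mathcal A$ be the algebra of Fourier transforms, in the variable $k$,
of finite measures, with the total variation norm. For $\Im k\geq0$, solve
$$p(x)=1-\int_x^\infty hq\,dy,\qquad q(x)=-\int_x^\infty e^{2ik(y-x)}hp\,dy$$
by iteration. The series converge uniformly for $\Im k\geq0$. For real $k$ they also converge in
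$\mathcal A$, with $\|p(x)\|_{\mathcal A}+\|q(x)\|_{\mathcal A}\leq e^{\|h\|_1}$. We have $p'=hq$ and
$q'=-2ikq+hp$. Hence $f_+=e^{ikx}(p+q)$ satisfies $Df_+=ike^{ikx}(p-q)$ and $D^*Df_+=k^2f_+$.

In the same way we construct $f_-=e^{-ikx}(\tilde p+\tilde q)$, with
$Df_-=-ike^{-ikx}(\tilde p-\tilde q)$ and $(\tilde p,\tilde q)\to(1,0)$ at $-\infty$. The Wronskian
is constant in $x$, and equals
$$f_-Df_+-f_+Df_-=2ik(p\tilde p-q\tilde q)=2ik\,d(k),\qquad d(k)=p(-\infty,k).$$
The series shows that $d-1$ is the Fourier transform of an $L^1$ function. For real $k$ we have
$(|p|^2-|q|^2)'=0$, so $|d(k)|\geq1$. By Wiener's lemma, $1/d\in\mathcal A$.

For $\Im k>0$ and $x\leq y$, the kernel of $(H-k^2)^{-1}$ is $-f_-(x,k)f_+(y,k)/(2ik\,d(k))$. It
extends continuously to real $k\neq0$. Also $H\geq0$ and $\ker H=\{0\}$, because
$\exp\int_0^xh\notin L^2$. So Stone's formula gives, for $\ep>0$ and $x\leq y$,
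$$e^{-(\ep+it)H}(x,y)=\frac1{2\pi}\int_\R e^{-(\ep+it)k^2}\,\frac{f_-(x,k)f_+(y,k)}{d(k)}\,dk .$$
The last factor has $\mathcal A$-norm at most $e^{2\|h\|_1}\|1/d\|_{\mathcal A}$. For every real $s$,
$$\Big|\frac1{2\pi}\int_\R e^{-(\ep+it)k^2+iks}dk\Big|\leq(4\pi|t|)^{-1/2}.$$
The kernel is symmetric, so it is bounded by $C|t|^{-1/2}$ for all $x,y$. Letting $\ep\to0$
completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{BV} V. Banica, N. Visciglia, \emph{Scattering for NLS with a delta potential},
J. Differential Equations 260 (2016), 4410--4439.
\bibitem{Ba} J. E. Barab, \emph{Nonexistence of asymptotically free solutions for a nonlinear
Schr\"odinger equation}, J. Math. Phys. 25 (1984), 3270--3273.
\bibitem{BGTV} N. Burq, V. Georgiev, N. Tzvetkov, N. Visciglia, \emph{$H^1$ scattering for
mass-subcritical NLS with short-range nonlinearity and initial data in $\Sigma$}, Ann. Henri
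Poincar\'e 24 (2023), 1355--1376.
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations},
J. Funct. Anal. 179 (2001), 409--425.
\bibitem{CGT} J. Colliander, M. Grillakis, N. Tzirakis, \emph{Tensor products and correlation
estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009),
920--968.
\bibitem{CM} S. Cuccagna, M. Maeda, \emph{On stability of small solitons of the 1-D NLS with a
trapping delta potential}, SIAM J. Math. Anal. 51 (2019), 4311--4331.
\bibitem{DZ} P. D'Ancona, A. Zanni, \emph{Scattering for the defocusing NLS on the line with variable
coefficients}, arXiv:2303.16269.
\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the defocusing,
$L^2$-critical, nonlinear Schr\"odinger equation when $d=1$}, Amer. J. Math. 138 (2016), 531--569.
\bibitem{FV} L. Forcella, N. Visciglia, \emph{Double scattering channels for 1D NLS in the energy
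space and its generalization to higher dimensions}, arXiv:1610.05496.
\bibitem{GS} M. Goldberg, W. Schlag, \emph{Dispersive estimates for Schr\"odinger operators in
dimensions one and three}, Comm. Math. Phys. 251 (2004), 157--178.
\bibitem{HMP} R. Hryniv, Ya. Mykytyuk, P. Perry, \emph{Inverse scattering for Schr\"odinger operators
with Miura potentials, II}, Comm. Partial Differential Equations 36 (2011), 1587--1623.
\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998),
955--980.
\bibitem{La1} D. Lafontaine, \emph{Scattering for NLS with a potential on the line},
arXiv:1609.01993.
\bibitem{La2} D. Lafontaine, \emph{Scattering for NLS with a sum of two repulsive potentials},
arXiv:1812.04968.
\bibitem{LS} D. Lafontaine, B. Shakarov, \emph{Scattering for defocusing cubic NLS under locally
damped strong trapping}, arXiv:2502.06306.
\bibitem{Na} K. Nakanishi, \emph{Energy scattering for nonlinear Klein--Gordon and Schr\"odinger
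equations in spatial dimensions 1 and 2}, J. Funct. Anal. 169 (1999), 201--225.
\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications},
Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.
\bibitem{RS} I. Rodnianski, W. Schlag, \emph{Time decay for solutions of Schr\"odinger equations with
rough and time-dependent potentials}, Invent. Math. 155 (2004), 451--513.
\bibitem{SS} A. Soffer, G. Stewart, \emph{Scattering and localized states for defocusing nonlinear
Schr\"odinger equations with potential}, arXiv:2402.11366.
\bibitem{ST} G. Staffilani, D. Tataru, \emph{Strichartz estimates for a Schr\"odinger operator with
nonsmooth coefficients}, Comm. Partial Differential Equations 27 (2002), 1337--1372.
\bibitem{TY} Y. Tsutsumi, K. Yajima, \emph{The asymptotic behavior of nonlinear Schr\"odinger
equations}, Bull. Amer. Math. Soc. 11 (1984), 186--188.
\bibitem{IS} \emph{Global well-posedness and scattering for the mass-critical NLS with an
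inverse-square potential}, preprint, arXiv:2612.07336.
\end{thebibliography}
\end{document}
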